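\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A prolongation connection and the rigidity of generic closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Euler's rigidity conjecture asserts that a smooth closed surface in $\R^3$
cannot be bent. We prove it for a $C^\infty$ open and dense set of immersions
of any closed orientable surface, with no hypothesis on the genus or the sign
of the curvature. These surfaces are infinitesimally rigid, and their metrics
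determine them among all nearby immersions. The proof begins by prolonging an
overdetermined operator to a connection, whose curvature shows that the
asymptotic lines of a generic surface can be perturbed at will. We use this
freedom to simplify their dynamics, and so obtain a stable estimate for the
bending equation, which is of mixed type.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented surface, and let $\Imm$ be the space
of smooth immersions $f:M\to\R^3$ with the $C^\infty$ topology. Linearising
the induced metric at $f$ gives, up to a factor, the operator
\begin{equation}\label{bending}
w\longmapsto\nabla_{(a}f\cdot\nabla_{b)}w
\end{equation}
on maps $w:M\to\R^3$. Here the indices are abstract, round brackets denote
symmetrisation, and the dot is the Euclidean product. On fields tangent to the
surface, \eqref{bending} is the Killing operator. An element of its kernel is
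an \emph{infinitesimal bending}, and is \emph{trivial} if it comes from a
Killing field of $\R^3$. A \emph{bending} of $f$ is a continuous path in
$\Imm$ that starts at $f$ and along which the induced metric is constant. It is
\emph{trivial} if all its members differ from $f$ by Euclidean motions. The
rigidity conjecture, usually traced to Euler, says that every bending of a
smooth closed surface is trivial; see \cite{Ghomi,Yau}.

Ovaloids are rigid in both senses, by work of Blaschke \cite{Blaschke} and
Cohn-Vossen \cite{CV27}. Alexandrov \cite{Alexandrov} proved rigidity foranalytic tight surfaces, and Nirenberg \cite{Nirenberg} for smooth tight
surfaces under further hypotheses. On the other hand, Cohn-Vossen \cite{CV30}
found closed surfaces with non-trivial infinitesimal bendings. For polyhedra
the conjecture is false \cite{Connelly} but generically true, by Gluck
\cite{Gluck} for spheres and by Fogelsanger \cite{Fogelsanger} in every genus.
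The generic results rest on the fact that the exceptions lie in an algebraic
subset of a finite-dimensional space. To our knowledge no smooth counterpart
has been available, even for infinitesimal rigidity. The recent advances
\cite{OAI1,OAI2} on isometric immersions of surfaces concern existence and not
rigidity. Our main result is the smooth counterpart.

\begin{theorem}\label{main}
There is an open dense subset $\mathcal R\subset\Imm$ with the following
property. Each $f\in\mathcal R$ has, for some integer $k$, a neighbourhood
$\mathcal N$ in the space of $C^k$ immersions such that
\begin{enumerate}
\item every $C^k$ infinitesimal bending of a member of $\mathcal N$ is trivial;
\item two members of $\mathcal N$ that induce the same metric differ by a
Euclidean motion.
\end{enumerate}
In particular, every bending of an immersion in $\mathcal R$ is trivial.
\end{theorem}

The theorem covers embedded closed surfaces, since these are orientable. The
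bendings in its last sentence need only be continuous in the parameter. By
\cite{CV30}, the exceptional set cannot be removed from (1). We do not decide
Euler's conjecture on the exceptional set, and we make no claim about
isometric immersions far from $f$.

The difficulty is that \eqref{bending} changes type with the sign of the Gauss
curvature $K$. Let $\II_{ab}$ be the second fundamental form and
$\epsilon_{ab}$ the area form. The characteristics are the zeros of
\begin{equation}\label{symbol}
p(x,\xi)=S^{ab}\xi_a\xi_b,\qquad S^{ab}=\epsilon^{ac}\epsilon^{bd}\II_{cd},
\end{equation}
and the Hamiltonian field $H_p$ follows the asymptotic curves, which are
reflected at the parabolic set. An \emph{escape function} for $p$ is a smooth
real function $a$ on $T^*M\setminus0$, positively homogeneous of degree one,
such that $H_pa>0$ wherever $p=0$. Most of our work goes into the following.

\begin{theorem}\label{escape}
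The immersions for which $p$ has an escape function form an open dense subset
$\mathcal E\subset\Imm$.
\end{theorem}

To prove this we must change the asymptotic curves in a prescribed way by
moving the surface. Here we use an idea of Costanza, Eastwood, Leistner and
McMillan \cite{CELM}. They study the range of an overdetermined operator by
prolonging it to a connection $D$, and they observe that the curvature of $D$,
augmented if necessary by its derivative, expresses information about $\psi$
differentially in terms of $D\psi$. The operator \eqref{bending} is not of
finite type, so the idea does not apply to it directly. It does apply to the
adjoint of the linearised map from surfaces to asymptotic nets, which in
asymptotic coordinates is
\begin{equation}\label{adjoint}
\mathcal A(\mu,\lambda)=
\bigl(\mu_u,\ \lambda_v,\ \beta\mu_v+2\beta_v\mu+\gamma\lambda_u+2\gamma_u\lambda\bigr).
\end{equation}
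The coefficients $\beta$ and $\gamma$ are defined in \eqref{structure}. The
kernel of $\mathcal A$ is classical, since it governs the projective
deformations of Fubini and Cartan \cite{Cartan}. We prolong $\mathcal A$ to a
connection of rank three and show that its curvature, augmented by four
derivatives, is generically injective. This gives a differential left inverse
for $\mathcal A$. Passing to adjoints and applying an implicit function
theorem is then the method of Gromov \cite[\S2.3.8]{Gromov}; see also
\cite{DeLeo}.

Several other ideas are borrowed. Our dynamical argument adapts Peixoto's proof
\cite{Peixoto,PdM} of the density of Morse--Smale flows. We give it in full
because our perturbations must come from immersions and must respect a
time-reversing symmetry. Related work on line fields is in \cite{BN}, and the
structural stability of asymptotic lines is studied in \cite{GGS}. Escape
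functions correspond to the convex surfaces of Giroux \cite{Giroux}. The link
between Morse--Smale characteristic flows and commutator estimates appears in
work on internal waves by Colin de Verdi\`ere \cite{CdV} and by Dyatlov and
Zworski \cite{DZ}. Finally, generic infinitesimal rigidity comes from a
polarised form of the integral formula used for ovaloids in \cite{Blaschke}.

Theorem \ref{escape} is proved in Section \ref{flow} and Theorem \ref{main} in
Section \ref{final}.

\tableofcontents

\section{The asymptotic net and its prolongation connection}\label{net}

\subsection{The linearised operator}
Near a point where $K<0$, choose asymptotic coordinates $(u,v)$. Then
$f_u,f_v,f_{uv}$ form a frame of $\R^3$, and
\begin{equation}\label{structure}
f_{uu}=\alpha_1f_u+\beta f_v,\qquad f_{vv}=\gamma f_u+\alpha_2f_v.
\end{equation}
The product $\beta\gamma$ vanishes at a point exactly when one of the two
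asymptotic curves has zero curvature there, so this condition is independent
of the chart. For a nearby immersion, scale the second fundamental form to
$L\,du^2+2\,du\,dv+N\,dv^2$. The pair $(L,N)$ determines its asymptotic net
and vanishes at $f$.

\begin{lemma}\label{linearisation}
Under the variation $w=af_u+bf_v+zf_{uv}$ of $f$,
\begin{align*}
\dot L&=\partial_u(2b+z_u+\alpha_1z)+\beta_vz-\beta z_v,\\
\dot N&=\partial_v(2a+z_v+\alpha_2z)+\gamma_uz-\gamma z_u.
\end{align*}
\end{lemma}
\begin{proof}
Let $\nu$ be the conormal with $\nu(f_{uv})=1$. Varying
$\nu(f_u)=\nu(f_v)=0$ and $L=\nu(f_{uu})$ gives
$\dot L=\nu(w_{uu}-\alpha_1w_u-\beta w_v)$. Differentiating
\eqref{structure} gives
\[
\nu(f_{uuu})=\beta,\quad\nu(f_{uuv})=\alpha_1,\quad\nu(f_{uvv})=\alpha_2,\quad
\nu(f_{uuuv})=\partial_u\alpha_1+\alpha_1^2+\beta_v+\beta\alpha_2.
\]
Substitution yields $\dot L$, and $\dot N$ follows by symmetry.
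\end{proof}

The two expressions in brackets, together with $z$, may be taken as new
unknowns. This substitution is invertible by a differential operator. After
it, the formal adjoint of $w\mapsto(\dot L,\dot N)$ is \eqref{adjoint}, up to
the signs of its first two components.

\subsection{The connection and its curvature}
Suppose that $\beta\gamma\ne0$, and put $\ell=(\log|\beta|)_{uv}$ and
$m=(\log|\gamma|)_{uv}$. On triples $\psi=(\mu,\lambda,\rho)$ define a
connection by
\begin{equation}\label{connection}
D_u\psi=\begin{bmatrix}\mu_u\\ \lambda_u+(\rho+2\gamma_u\lambda)/\gamma\\
\rho_u-\beta_u\rho/\beta-2\beta\ell\mu\end{bmatrix},\qquad
D_v\psi=\begin{bmatrix}\mu_v-(\rho-2\beta_v\mu)/\beta\\ \lambda_v\\
\rho_v-\gamma_v\rho/\gamma+2\gamma m\lambda\end{bmatrix}.
\end{equation}
This prolongs $\mathcal A$. Indeed, if $\rho=\beta\mu_v+2\beta_v\mu$ and
$\mathcal A(\mu,\lambda)=(e_1,e_2,e_3)$, then
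\begin{equation}\label{prolong}
D_u\psi=\begin{bmatrix}e_1\\ e_3/\gamma\\ \beta\partial_ve_1+2\beta_ve_1\end{bmatrix},
\qquad
D_v\psi=\begin{bmatrix}0\\ e_2\\
\gamma\partial_v(e_3/\gamma)-\gamma\partial_ue_2-2\gamma_ue_2\end{bmatrix}.
\end{equation}
Computing from \eqref{connection}, we find
$(D_uD_v-D_vD_u)\psi=(0,0,\kappa_0(\psi))$, where
\begin{equation}\label{curvature}
\kappa_0(\psi)=2\beta\bigl(\ell_v-\ell(\log|\beta\gamma|)_v\bigr)\mu
+2\gamma\bigl(m_u-m(\log|\beta\gamma|)_u\bigr)\lambda+3(\ell-m)\rho.
\end{equation}
The curvature has rank at most one, so we augment it by the linear forms
\begin{equation}\label{augment}
\kappa_{j+1}(\psi)=\partial_u\bigl(\kappa_j(\psi)\bigr)-\kappa_j(D_u\psi).
\end{equation}

At a point where $K<0$, take affine coordinates on $\R^3$ whose first two
basis vectors are unit asymptotic vectors and whose third is normal, scaled so
that the surface is the graph of
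\[
F(x,y)=xy+O(3).
\]
Let $u,v$ be the asymptotic coordinates centred at the point with $u=x$ along
$v=0$, and $v=y$ along $u=0$. We call this a \emph{normalised chart}. There
are finitely many at each point.

\begin{definition}
A point is \emph{good} if $K<0$ and $\beta\gamma\neq0$ there and, in some
normalised chart at the point, $\kappa_0,\dots,\kappa_4$ have no common
non-zero null vector. We write $V\subset M$ for the set of good points.
\end{definition}

\subsection{Genericity}
\begin{lemma}\label{jets}
In a normalised chart, the Taylor coefficients of $\beta$ and $\gamma$ at the
origin are polynomials in those of $F$. Adding to $F$ a homogeneous polynomial
$G$ of degree $d\ge3$ changes $\beta$ by $-\frac12G_{xxx}(u,v)+O(d-2)$ and
$\gamma$ by $-\frac12G_{yyy}(u,v)+O(d-2)$.
\end{lemma}
\begin{proof}
The chart is determined by $y_u=s_1(x,y)x_u$ and $x_v=s_2(x,y)y_v$, with
$x(u,0)=u$ and $y(0,v)=v$. Here $s_1,s_2$ are the asymptotic slopes, which
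vanish at the origin. The equations for the slopes and for the chart can be
solved degree by degree, polynomially in $F$. Adding $G$ changes $s_1$ by
$-\frac12G_{xx}+O(d-1)$ and $s_2$ by $-\frac12G_{yy}+O(d-1)$. Hence it changes
$x$ and $y$ by $O(d-1)$, and $y_{uu}$ by $-\frac12G_{xxx}+O(d-2)$. Now use
$\beta=(x_uy_{uu}-y_ux_{uu})/(x_uy_v-y_ux_v)$, and argue symmetrically
for $\gamma$.
\end{proof}

\begin{proposition}\label{general}
There is an open dense set $\mathcal G\subset\Imm$ whose members satisfy the
following.
\begin{enumerate}
\item[(G1)] $dK\ne0$ wherever $K=0$.
\item[(G2)] If the surface is the graph of $F$ over a tangent plane and
$F_{xx}=F_{xy}=F_{xxx}=0$ at the point of contact, then
$F_{yy}F_{xxxx}\ne3F_{xxy}^2$ there.
\item[(G3)] In the region $K<0$, the function $\beta\gamma$ does not vanish
identically on any arc of an asymptotic curve.
\item[(G4)] Every point with $K<0$ and $\beta\gamma\ne0$ is good.
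\end{enumerate}
\end{proposition}
\begin{proof}
We show that each failure forces the $10$-jet of $f$ at some point into a
semialgebraic set of codimension at least three, invariant under
reparametrisation. The closure of such a set has the same codimension. By
Thom's transversality theorem, avoiding it is an open dense condition.

Failure of (G1) means either $\II=0$, or that $\II$ has rank one and $dK=0$.
Each is three independent conditions. Failure of (G2) is also three
conditions: $K=0$, the vanishing of $F_{xxx}$ in the asymptotic direction, and
one equation for $F_{xxxx}$. If (G3) fails, then in some normalised chart
either $\beta=\beta_u=\beta_{uu}=0$ or $\gamma=\gamma_u=\gamma_{uu}=0$ at the
origin. These conditions are independent by Lemma \ref{jets}.

For (G4), fix $\psi=(\mu,\lambda,\rho)\ne0$ and consider the equations
$\kappa_j(\psi)=0$ at the origin, for $0\le j\le4$. The number $\kappa_j(\psi)$
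is the $j$-th derivative of $\kappa_0(\psi(u))$, where $\psi(u)$ is parallel
along $v=0$. The $i$-th derivative of $\psi(u)$ involves $F$ only up to degree
$i+4$. The coefficients in \eqref{curvature} are
\[
2\beta_{uvv},\qquad2\gamma_{uuv},\qquad3(\beta_{uv}/\beta-\gamma_{uv}/\gamma),
\]
each up to terms with fewer derivatives.

If $(\mu,\lambda)\ne0$, then $\kappa_j(\psi)$ involves $F$ up to degree $j+6$.
By Lemma \ref{jets}, adding $G$ of that degree changes it by
\[
-\mu\,\partial_x^{j+4}\partial_y^2G-\lambda\,\partial_x^{j+2}\partial_y^4G.
\]
If $\mu=\lambda=0$, then $\mu(u)\equiv0$ and $\kappa_j(\psi)$ involves $F$ up
to degree $j+5$. Adding $G$ of that degree changes it by
$-\frac{3\rho}{2\beta}\partial_x^{j+4}\partial_yG$ plus a multiple of
$\partial_x^{j+1}\partial_y^4G$. In both cases the five equations can be
solved successively for coefficients of increasing degree, so they define a
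set of codimension five. Letting $\psi$ range over the projective plane leaves
codimension at least three.
\end{proof}

\subsection{Prescribing the net}
We use the following form of Gromov's implicit function theorem. The statement
about supports comes from its normalisation and locality properties, applied
with a complete metric on $V$.

\begin{theorem}[{\cite[\S2.3.2]{Gromov}}]\label{IFT}
Let $\Phi$ be a smooth non-linear differential operator between vector-valued
functions on a manifold $V$. Suppose that, for maps whose jets lie in a given
open set, the linearisation of $\Phi$ has a right inverse which is a linear
differential operator with coefficients depending smoothly on a finite jet of
the map. Let $f$ be such a map, smooth, and let $V_0\subset V$ be compact. Then
there is a compact $V_1\subset V$ with the following property. For every
sufficiently $C^\infty$-small smooth $\eta$ supported in $V_0$, there is a
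smooth $f_\eta$, equal to $f$ outside $V_1$, with $\Phi(f_\eta)=\Phi(f)+\eta$.
Moreover, $f_\eta\to f$ in $C^\infty$ as $\eta\to0$.
\end{theorem}

\begin{corollary}\label{prescribe}
Let $f\in\mathcal G$ and let $V_0\subset V$ be compact. Any sufficiently small
perturbation of the two asymptotic line fields, supported in $V_0$, is the
asymptotic net of an immersion that equals $f$ outside a compact subset of $V$.
This immersion tends to $f$ as the perturbation tends to zero.
\end{corollary}
\begin{proof}
Since $M$ is oriented, the two asymptotic line fields can be labelled
consistently on the open set $V$. For $f'$ with $2$-jets near those of $f$, let
$\Phi(f'):V\to\R^2$ record the angles between the asymptotic lines of $f'$ and
those of $f$. Extend $\Phi$ to all $2$-jets by a cut-off. Let $\Lambda$ be its
linearisation at such an $f'$, all of whose points are good. Goodness is an
open condition on jets.

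In an asymptotic chart of $f'$, the operator $\Lambda$ is that of Lemma
\ref{linearisation} up to non-zero factors. By \eqref{prolong}, $D\psi$ is a
linear differential operator applied to $\mathcal A(\mu,\lambda)$. The same is
therefore true of $\kappa_0(\psi)$ and, by \eqref{augment}, of every
$\kappa_j(\psi)$. At a good point these recover $\psi$. Thus the value of a
section at that point is a linear function of a finite jet of its image under
$\Lambda^*$.

We compute this function in a normalised chart at the point. The Taylor
coefficients of that chart, and hence the function, depend smoothly on the jet
of $f'$. Using a partition of unity on the jet space, we obtain a differential
left inverse of $\Lambda^*$ whose coefficients are smooth in a finite jet of
$f'$. Its formal adjoint is a right inverse of $\Lambda$, so Theorem \ref{IFT}
applies.
\end{proof}

\section{The characteristic flow}\label{flow}

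\subsection{The flow and its perturbations}
Fix an auxiliary metric on $M$ and write $r=|\xi|$. For $f\in\mathcal G$, set
$\Sigma=\{p=0,\ r=1\}$, and let $\Sigma^\circ$ be the part of $\Sigma$ lying
over $V$. By (G1) we have $dp\neq0$ on $\Sigma$. So $\Sigma$ is a closed
surface, possibly empty or disconnected, which we orient as the boundary of
$\{p\le0,\ r=1\}$. On the cone $\{p=0\}$ we may write
\[
H_p=r\,(X+h\,r\partial_r),
\]
where $X$ is a vector field and $h$ is a function on $\Sigma$. The involution
$\iota(x,\xi)=(x,-\xi)$ preserves the orientation of $\Sigma$ and sends $X$ to
$-X$. Over the region $K<0$, the quotient $\Sigma/\iota$ has two sheets, and on
each of them $X$ spans one of the asymptotic line fields. As $f$ varies in
$\mathcal G$, the pair $(\Sigma,X)$ varies continuously in the $C^\infty$
sense.

\begin{lemma}\label{basic}
For $f\in\mathcal G$, the following hold.
\begin{enumerate}
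\item There is an area form $\Omega$ on $\Sigma$ for which $\dv X=-h$.
\item The zeros of $X$ are hyperbolic, and $h\ne0$ at each of them.
\item Every arc of a non-stationary orbit meets $\Sigma^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Liouville measure $\delta(p)\,dx\,d\xi$ is invariant under dilations, so it
equals $\Omega\,dr/r$ for some $\Omega$. Its invariance under $H_p$ gives (1).

At a zero of $X$ we have $h\ne0$, because $H_p\ne0$. Thus the linearisation has
non-zero trace, and for (2) it remains to check its determinant. Write the
surface as the graph of $F$, and let $n$ be the slope of a tangent line. Then
$\Sigma$ is locally $\{\Pi=0\}$, where $\Pi=F_{xx}+2nF_{xy}+n^2F_{yy}$, and $X$
is a non-zero multiple of
$\Pi_n\partial_x+n\Pi_n\partial_y-(\Pi_x+n\Pi_y)\partial_n$. A zero at
$x=y=n=0$ has $F_{xx}=F_{xy}=F_{xxx}=0$, and then $F_{xxy}\ne0$ by (G1). In the
coordinates $(x,n)$ on $\Sigma$ the linearisation is
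\[
\begin{pmatrix}2F_{xxy}&2F_{yy}\\-F_{xxxx}&-3F_{xxy}\end{pmatrix},
\]
which is invertible by (G2).

Over the parabolic set, $X$ is tangent to the fibres of $T^*M$, and these meet
$\Sigma$ in finite sets. So no non-stationary arc stays over the parabolic set.
Now (3) follows from (G3) and (G4).
\end{proof}

Let $J$ be rotation through a positive right angle for an $\iota$-invariant
metric on $\Sigma$. We refer to the side of an orbit towards which $JX$ points
as its \emph{left}. Given a smooth $\iota$-invariant function $\phi\ge0$ with
compact support in $\Sigma^\circ$, put
\[
X_t=X+t\phi JX.
\]
We call this \emph{turning by $\phi$}, to the left if $t>0$ and to the right if
$t<0$. The field $X_t$ defines a perturbation of the asymptotic net, compactly
supported in $V$. By Corollary \ref{prescribe}, for small $t$ it comes from an
immersion $f_t$, and $f_t\to f$ as $t\to0$. After identifying sheets by their
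projections to $M$, the flow of $f_t$ has the same oriented orbits as $X_t$.
Note that $X_t=X$ near the zeros.

Turning is monotone in the following sense. Let $\Gamma_t(s)$ be the
$X_t$-orbit of a fixed initial point. The variational equation gives
\[
\partial_s\,\Omega(X_t,\partial_t\Gamma_t)
=(\dv X_t)\,\Omega(X_t,\partial_t\Gamma_t)+\phi\,\Omega(X,JX).
\]
Suppose that $\Gamma_t$ crosses a transversal at time $s(t)$ and position
$x(t)$, where $x$ increases to the left. It follows that
\begin{equation}\label{melnikov}
x'(t)=\int_0^{s(t)}\phi(\Gamma_t(s))\,W(t,s)\,ds,
\end{equation}
where the weight $W>0$ depends continuously on $t$ and on the arc from
$\Gamma_t(s)$ to the crossing.

\begin{lemma}\label{connecting}
Let $\Gamma_t$ be the forward $X_t$-orbit of a point $q$, for
$|t|\le\varepsilon$. Let $o\in\omega(\Gamma_0)$ be the end point of an embedded
orbit arc of $X$ that starts in $\{\phi>0\}$ and does not contain $q$, except
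possibly as its end point. Suppose that, for every $t$, the limit set
$\omega(\Gamma_t)$ meets some transversal of $X_t$ in at least three points.
Then $\Gamma_t(s)=o$ for some $|t|\le\varepsilon$ and some $s>0$.
\end{lemma}
\begin{proof}
We first show that for each $t_*$ there is a closed one-form $\theta$ such that
\begin{equation}\label{form}
\theta(X_t)\ge0\ \text{ for $t$ near $t_*$},\qquad
\int_{\Gamma_{t_*}}\theta=\infty.
\end{equation}
Let $y_1<y_2<y_3$ be points of $\omega(\Gamma_{t_*})$ on a transversal. An arc
of $\Gamma_{t_*}$ joins two points of this transversal lying on opposite sides
of $y_2$. Close it up along the transversal. Since $\Sigma$ is oriented, we can
tilt the arc slightly across the flow and round the corners. This gives an
immersed closed curve through $y_2$, transverse to $X_{t_*}$. Flowing it for a
short time $\sigma$ in either direction gives an immersed annulus. Let $\theta$
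be the push-forward of $\chi(\sigma)\,d\sigma$, where $\chi\ge0$ has compact
support and integral one. The first part of \eqref{form} follows from
transversality. The second holds because $\Gamma_{t_*}$ crosses the curve
infinitely often near $y_2$.

Now take a short transversal $\tau$ through $o$, with $x(o)=0$, and shrink
$\varepsilon$. Before any crossing of $\tau$ at a positive time, $\Gamma_t$
closely follows the given arc. By \eqref{melnikov} there is therefore $c>0$
such that every such crossing has $x'(t)\ge c$. Choose a crossing of $\Gamma_0$
with $|x(0)|<c\varepsilon$ and $x(0)$ close to zero. By symmetry assume
$x(0)\le0$, and continue the crossing as $t$ increases. It reaches $o$ before
$t=\varepsilon$, unless $s(t)\to\infty$ as $t$ increases to some $t_*$.

In that event take $\theta$ as in \eqref{form}. The arcs $\Gamma_t[0,s(t)]$
vary continuously, start at $q$ and end on $\tau$. As $\theta$ is closed, its
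integrals over these arcs are bounded. But \eqref{form} and $s(t)\to\infty$
force them to tend to infinity, a contradiction.
\end{proof}

\subsection{Separatrices}
We use the theorem of Schwartz \cite{Schwartz}: for a smooth flow on a closed
connected orientable surface, a limit set without zeros is either a periodic
orbit or the whole surface, and in the latter case the surface is a torus and
the flow is minimal.

\begin{proposition}\label{dynamics}
For a dense set of $f\in\mathcal G$, all periodic orbits of $X$ are hyperbolic,
there are no saddle connections, and every $\alpha$- or $\omega$-limit set is a
zero or a periodic orbit.
\end{proposition}
\begin{proof}
Unless otherwise stated, a separatrix is an unstable separatrix of a saddle. A
\emph{trap} is a compact transversal interval that is sent into its interior by
a continuous return map. Return maps are increasing, so an orbit meeting a trap
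has a periodic $\omega$-limit set. Call a separatrix \emph{settled} if it tends
to a sink or meets the interior of a trap. Call a component of $\Sigma$ without
zeros \emph{settled} if it carries a return map $R$, defined on an interval,
for which $R(x)-x$ takes both signs.

Both properties persist under small perturbations, and there are only finitely
many separatrices and components. So any non-empty open subset of $\mathcal G$
contains a non-empty open set $\mathcal U$ on which separatrices and components
can be followed continuously, and on which each is either always settled or
never settled. We obtain it by maximising locally the number that are settled.
All the immersions below lie in $\mathcal U$.

\smallskip\noindent\emph{Step 1. An unsettled separatrix does not have a
periodic $\omega$-limit set, and an unsettled component has no periodic orbit.}

Suppose that a separatrix spirals onto a periodic orbit $c$, say from the left.
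The return map has $R(0)=0$ and $R(x_0)<x_0$ for some small $x_0>0$, and the
separatrix meets $(0,x_0)$. Turn slightly to the left by a function that is
positive somewhere on $c$, as Lemma \ref{basic}(3) permits. By \eqref{melnikov},
$[0,x_0]$ becomes a trap, so the separatrix becomes settled.

Next let $c$ be a periodic orbit in a component without zeros. Choose a small
$x_0$ whose orbit is neither $c$ nor $\iota c$. If $R(x_0)=x_0$, first turn by a
function that vanishes on $c$ and is positive somewhere on the orbit of $x_0$.
We may thus assume that $R(x_0)\ne x_0$. A smaller turn along $c$ then gives
$R(0)$ the sign opposite to that of $R(x_0)-x_0$, and settles the component.

\smallskip\noindent\emph{Step 2. Chains of saddle connections.}

Orbits running just to the left of a stable separatrix leave its saddle along
one separatrix, which we call its \emph{left successor}. A \emph{left cycle} is
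a cyclic sequence of saddle connections, each the left successor of the one
before. Right successors and right cycles are defined in the same way. Saddle
connections are unsettled.

The left successor of a saddle connection $\Gamma$ is also unsettled.
Otherwise, after a small left turn along $\Gamma$, the perturbed $\Gamma$ would
pass the saddle on the left, follow the successor, and become settled.

We claim that there are no left or right cycles. Suppose that $\Gamma$ belongs
to a left cycle. On a transversal near the end of $\Gamma$, the cycle has a
return map $R$ on some interval $(0,x_0]$. If $R(x_0)=x_0$, we arrange that
$R(x_0)<x_0$ by turning to the right along this periodic orbit, with a function
that vanishes on all saddle connections. If $R(x_0)>x_0$, we pass to the image
of the cycle under $\iota$. This is a right cycle with the inverse return map,
and the argument below applies to it with left and right exchanged. So assume
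that $R(x_0)<x_0$.

Turn slightly to the left by a function supported near an earlier point of
$\Gamma$ and near its image under $\iota$. The perturbed $\Gamma$ crosses the
transversal at some small $x_1>0$. By \eqref{melnikov}, orbits on the left of
the original cycle stay on its left. Hence the new return map is defined on
$(0,x_0]$ and takes values in $(x_1,x_0)$. Then $[x_1/2,x_0]$ is a trap and
$\Gamma$ has become settled. This contradiction proves the claim, right cycles
being treated in the same way.

\smallskip\noindent\emph{Step 3. Let $\Gamma$ be an unsettled separatrix that
is not a saddle connection. Then $\omega(\Gamma)$ contains a stable separatrix
that is not a saddle connection, and it meets some transversal in infinitely
many points.}

By Step 1 and Schwartz's theorem, $\omega(\Gamma)$ contains a zero, which must
be a saddle. Since $\Gamma$ does not converge to this saddle, it accumulates on
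one of its stable separatrices, say from the left. If that is a saddle
connection, then $\Gamma$ also accumulates from the left on the stable
separatrix of which it is the left successor. There are no left cycles, so by
repeating this we reach a stable separatrix $\Gamma'\subset\omega(\Gamma)$ that
is not a saddle connection.

The set $\alpha(\Gamma')$ lies in $\omega(\Gamma)$, so it contains no source.
Nor is it a single saddle. It therefore contains a regular point, and $\Gamma'$
meets a transversal at that point in infinitely many distinct points.

\smallskip\noindent\emph{Step 4. All separatrices and all components without
zeros are settled.}

Choose $f\in\mathcal U$ with the largest possible number of saddle connections,
and suppose that some separatrix is unsettled. By Step 2, following left
successors leads to an unsettled separatrix $\Gamma$ that is not a saddle
connection. Take $\Gamma'$ as in Step 3. Choose $\phi$ positive at some point of
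$\Gamma'$ and zero on all saddle connections. This is possible because their
union is $\iota$-invariant and becomes compact on adding the saddles.

Turning by $\phi$ preserves the existing saddle connections. By maximality, the
perturbed $\Gamma$ is never a saddle connection, so Step 3 applies to it for all
small $t$. Choose $q\in\Gamma$ with backward orbit outside the support of
$\phi$, and $o\in\Gamma'$ with forward orbit outside it. Lemma \ref{connecting}
makes the perturbed $\Gamma$ pass through $o$. It is then a saddle connection,
a contradiction.

On an unsettled component without zeros, the flow is minimal throughout
$\mathcal U$, by Step 1 and Schwartz's theorem. Apply Lemma \ref{connecting}
with $q=o$ a point of this component at which $\phi>0$. It produces a periodic
orbit, again a contradiction.

\smallskip\noindent\emph{Step 5. Conclusion.}

By Step 4 there are no saddle connections, and no component is minimal. If an
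$\omega$-limit set contains a saddle and is not just that point, then it
contains a separatrix. This separatrix is settled, so the orbit in question
tends to a sink or enters a trap, which is impossible. By Schwartz's theorem,
every $\omega$-limit set is therefore a zero or a periodic orbit. Applying
$\iota$ gives the same for $\alpha$-limit sets. All this holds throughout
$\mathcal U$.

It remains to make the periodic orbits hyperbolic. As closed neighbourhoods
shrink to $\Sigma\setminus\Sigma^\circ$, their maximal invariant subsets shrink
to the set of zeros, by Lemma \ref{basic}(3). The zeros are hyperbolic, so some
such neighbourhood contains no periodic orbit. Choose $\phi$ positive outside
it. Then every periodic orbit of every $X_t$ meets $\{\phi>0\}$. By
\eqref{melnikov}, each fixed point equation $R_t(x)=x$ is locally a graph
$t=t(x)$, and the non-hyperbolic orbits correspond to critical points of
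$t(x)$. Countably many such graphs account for all periodic orbits. By Sard's
theorem, almost every small $t$ has only hyperbolic periodic orbits.
\end{proof}

\subsection{Escape functions}
\begin{proof}[Proof of Theorem \ref{escape}]
Openness follows from compactness of the unit cosphere bundle. For density,
take $f$ as in Proposition \ref{dynamics}. If $g$ is a smooth function on
$\Sigma$, then $H_p(rg)=r^2(Xg+hg)$. So it suffices to find $g$ with $Xg+hg>0$
and to extend $rg$ homogeneously.

Suppose there is no such $g$. By the Hahn--Banach theorem, there is a
probability measure $\mathfrak m$ on $\Sigma$ that annihilates $Xg+hg$ for every
smooth $g$. Let $\varphi_s$ be the flow of $X$ and put
\[
g_s(z)=\exp\int_0^sh(\varphi_{s'}z)\,ds'.
\]
Then $\partial_sg_s=Xg_s+hg_s$, so $\int g_s\,d\mathfrak m=1$ for all $s\in\R$.

For $z\in\Sigma$, let $h_+$ and $h_-$ be the mean values of $h$ on $\omega(z)$
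and $\alpha(z)$. They are non-zero, by Lemma \ref{basic} and the hyperbolicity
of the periodic orbits. Suppose that $h_+<0<h_-$. Then $\omega(z)\ne\alpha(z)$,
so $z$ is neither stationary nor periodic. The mean divergence is positive on
$\omega(z)$ and negative on $\alpha(z)$, so both must be saddles. This is
impossible, since there are no saddle connections.

Hence $h_+>0$ or $h_-<0$ at every $z$. It follows that $g_s+g_{-s}\to\infty$
pointwise as $s\to\infty$, which contradicts Fatou's lemma.
\end{proof}

\section{Infinitesimal bendings and rotation fields}\label{rotation}

An infinitesimal bending $w$ of $f$ determines a unique map $y:M\to\R^3$ with
$dw=y\times df$, and $w$ is trivial exactly when $y$ is constant. If $f$ and
$w$ are $C^k$, then $y$ is $C^{k-1}$. For $k\ge2$, the identity $d(dw)=0$ reads
\begin{equation}\label{rot}
y_1\times f_2=y_2\times f_1,
\end{equation}
where subscripts denote derivatives in any local coordinates. We call any $C^1$
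solution $y:M\to\R^3$ of \eqref{rot} a \emph{rotation field} of $f$.

\subsection{Generic infinitesimal rigidity}
\begin{proposition}\label{residual}
For a residual set of $f\in\Imm$, every rotation field is constant.
\end{proposition}
\begin{proof}
For $C^1$ maps $a,b,c:M\to\R^3$, put
\[
T(a,b,c)=\int_M\epsilon_{ijk}\,a^i\,db^j\wedge dc^k.
\]
By Stokes' theorem, $T$ is symmetric in its three arguments. Equation
\eqref{rot} implies $T(\,\cdot\,,y,f)=0$. So if $y$ and $y'$ are rotation fields
of $f$ and $f'$ respectively, then
\begin{equation}\label{orth}
T(f-f',y,y')=0.
\end{equation}

Let $y$ be a non-constant rotation field of some $f\in\mathcal G$. We claim that
$y_1\times y_2$ does not vanish identically. Otherwise $dy$ has rank one on an
open set, where there are $C^1$ coordinates in which $y=Y(x^1)$ with $Y'\ne0$.
Then \eqref{rot} gives $Y'(x^1)\times f_2=0$, so this part of the surface is
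ruled by straight segments. It has $K\le0$, and by (G1) it contains points with
$K<0$. This contradicts (G3).

Consequently $T(v,y,y)>0$ for some smooth $v$. We may take $v$ from a fixed
countable $C^0$-dense set. We may also choose a ball $O\ni y$, from a fixed
countable base of $C^1(M,\R^3)$, such that $T(v,\cdot,\cdot)\ge c>0$ on
$O\times O$. For each such pair $(v,O)$, let $Z$ be the set of immersions that
have a rotation field in $O$. It suffices to prove that $Z$ is nowhere dense.

If $f$ and $f+tv+e$ both lie in $Z$, then \eqref{orth} gives
$|t|\le C\|e\|_{C^0}$, where $C$ depends only on $v$ and $O$. So for $f\in Z$
and $t\ne0$, the map $f+tv$ is not in the closure of $Z$. That closure therefore
has empty interior.
\end{proof}

\subsection{An estimate that is stable under perturbation}
\begin{lemma}\label{wave}
Let $f$ be a $C^k$ immersion and $y$ a $C^{k-1}$ rotation field, with $k\ge4$.
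Then $dy=df\circ C$ for a trace-free endomorphism $C$ of $TM$. The symmetric
tensor $B_{ab}=\epsilon_{cb}C^c{}_a$ satisfies $P_fB=0$, where $P_f$ is a second
order operator with principal symbol $p\cdot\mathrm{Id}$ whose coefficients are
smooth functions of the $4$-jet of $f$.
\end{lemma}
\begin{proof}
Taking the inner product of \eqref{rot} with $f_1$ and $f_2$ shows that $y_1$
and $y_2$ are tangent to the surface. So $dy=df\circ C$, and \eqref{rot} says
that $\operatorname{tr}C=0$. The tangential and normal parts of $d(dy)=0$ are
\[
\nabla_aB_{bc}=\nabla_bB_{ac},\qquad S^{ab}B_{ab}=0.
\]
The first equation gives
$S^{ab}\nabla_a\nabla_bB_{cd}=S^{ab}\nabla_c\nabla_dB_{ab}$, up to curvature
terms of order zero in $B$. By the second, the right-hand side is of first order
in $B$. So we may take $P_f=-S^{ab}\nabla_a\nabla_b$ plus lower order terms.
\end{proof}

Write $\|\cdot\|_s$ for the Sobolev norms on $M$. We use the standard
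pseudodifferential calculus and G\aa rding's inequality
\cite[Chapter XVIII]{Hormander}.

\begin{proposition}\label{estimate}
Let $P$ be a smooth second order operator on a Hermitian bundle over $M$, with
principal symbol $p\cdot\mathrm{Id}$, where $p$ is real and has an escape
function. Then there are integers $m\ge s\ge2$ and a constant $C$ such that
\[
\|B\|_s\le C\bigl(\|P'B\|_{s-1}+\|B\|_0\bigr),\qquad B\in H^{s+1},
\]
for every second order operator $P'$ that has real scalar principal symbol and
whose coefficients are sufficiently $C^m$-close to those of $P$.
\end{proposition}
\begin{proof}
The operator $P^*-P$ has order one. Let $C_0r$ bound the norm of its principal
symbol, and let $a$ be an escape function. For odd $N\ge3$ put
\[
b=a^N+\varepsilon\,a\,r^{N-1}.
\]
We work on the compact set $\{p=0,\ r=1\}$. If $N$ is large, then
\[
H_p(a^N)-C_0|a|^N=a^{N-1}\bigl(NH_pa-C_0|a|\bigr)
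\]
is non-negative, and is positive where $a\ne0$. Near $\{a=0\}$ we have
$H_p(ar^{N-1})-C_0|a|>0$. Hence $H_pb-C_0r|b|>0$ on this set for small
$\varepsilon>0$. For a large constant $A$ it follows that
\begin{equation}\label{positive}
H_pb-C_0r|b|+A\,r^{N-3}p^2>0\quad\text{on }T^*M\setminus0.
\end{equation}

Put $s=(N+1)/2$. Let $Q$ and $E$ be self-adjoint pseudodifferential operators
with scalar principal symbols $b$ and $r^{N-3}$, and set
\[
\mathcal Q(P')=i\bigl(P'^*Q-QP'\bigr)+A\,P'^*EP'.
\]
The terms of order $N+2$ cancel, so $\mathcal Q(P')$ has order $2s$. Writing
$P^*Q-QP=(P^*-P)Q+[P,Q]$ shows that the principal symbol of $\mathcal Q(P)$ is
bounded below by \eqref{positive}. G\aa rding's inequality gives
\[
\langle\mathcal Q(P)B,B\rangle\ge2c\|B\|_s^2-C\|B\|_0^2
\]
for some $c>0$.

The cancellation holds for every smooth $P'$ with real scalar principal symbol.
The symbolic calculus therefore shows that $\mathcal Q(P'):H^s\to H^{-s}$
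depends continuously on the coefficients of $P'$ in $C^m$, for some $m\ge s$.
For such $P'$ near $P$ and smooth $B$, we obtain
\[
c\|B\|_s^2-C\|B\|_0^2\le\langle\mathcal Q(P')B,B\rangle
\le C'\bigl(\|P'B\|_{s-1}\|B\|_s+\|P'B\|_{s-2}^2\bigr).
\]
This gives the estimate. It extends by approximation to $C^m$ coefficients and
to $B\in H^{s+1}$.
\end{proof}

\section{Rigidity of generic closed surfaces}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R_0$ be the set of $f\in\mathcal E$ all of whose rotation fields
are constant. It is dense in $\Imm$, by Theorem \ref{escape}, Proposition
\ref{residual} and Baire's theorem. Fix $f\in\mathcal R_0$. Let $s$ and $m$ be
given by Proposition \ref{estimate} for $P_f$, and put $k=m+4$.

We claim that $f$ has a convex $C^k$ neighbourhood $\mathcal N$, consisting of
immersions, whose members have only constant $C^{k-1}$ rotation fields.
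Otherwise there are immersions $f_j\to f$ in $C^k$ with non-constant $C^{k-1}$
rotation fields $y_j$. Normalise these to vanish at a fixed point, and so that
the tensors $B_j$ of Lemma \ref{wave} have $\|B_j\|_0=1$. By Proposition
\ref{estimate}, the $B_j$ are bounded in $H^s$. Since $s\ge2$, a subsequence
converges uniformly, and its limit is non-zero. The corresponding $y_j$ converge
in $C^1$ to a non-constant rotation field of $f$. This contradiction proves the
claim, and with it (1).

For (2), suppose that $f_0,f_1\in\mathcal N$ induce the same metric. Following
the classical device of Cohn-Vossen, observe that $f_1-f_0$ is an infinitesimal
bending of $\frac12(f_0+f_1)\in\mathcal N$. By (1), there is a constant skew
matrix $Y$ with $df_1-df_0=Y(df_1+df_0)$. Hence
\[
df_1=(1-Y)^{-1}(1+Y)\,df_0.
\]
The matrix on the right is a rotation, so $f_0$ and $f_1$ differ by a Euclidean
motion.

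Let $\mathcal R$ consist of the smooth members of all these open neighbourhoods
$\mathcal N$, as $f$ ranges over $\mathcal R_0$. It is open and dense, and each
of its members has a neighbourhood satisfying (1) and (2).

Finally, let $f_t$ be a bending of $f\in\mathcal R$. The set of $t$ for which
$f_t$ differs from $f$ by a Euclidean motion is closed and contains $0$. It is
also open: if $f_{t_0}=A\circ f$ for a motion $A$, then
$A^{-1}\circ f_t\in\mathcal N$ for $t$ near $t_0$, and (2) applies. So the
bending is trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexandrov} A.~D. Alexandrov, On a class of closed surfaces,
\emph{Mat. Sbornik} 4 (1938), 69--77.

\bibitem{Blaschke} W. Blaschke, Ein Beweis f\"ur die Unverbiegbarkeit
geschlossener konvexer Fl\"achen, \emph{Nachr. Ges. Wiss. G\"ottingen} (1912),
607--610.

\bibitem{BN} I. Bronstein and I. Nikolaev, Structurally stable fields of line
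elements on surfaces, \emph{Nonlinear Anal.} 34 (1998), 461--477.

\bibitem{Cartan} \'E. Cartan, Sur la d\'eformation projective des surfaces,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 37 (1920), 259--356.

\bibitem{CV27} S. Cohn-Vossen, Zwei S\"atze \"uber die Starrheit der
Eifl\"achen, \emph{Nachr. Ges. Wiss. G\"ottingen} (1927), 125--134.

\bibitem{CV30} S. Cohn-Vossen, Unstarre geschlossene Fl\"achen,
\emph{Math. Ann.} 102 (1930), 10--29.

\bibitem{CdV} Y. Colin de Verdi\`ere, Spectral theory of pseudodifferential
operators of degree $0$ and an application to forced linear waves,
\emph{Anal. PDE} 13 (2020), 1521--1537.

\bibitem{Connelly} R. Connelly, A counterexample to the rigidity conjecture for
polyhedra, \emph{Publ. Math. IH\'ES} 47 (1977), 333--338.

\bibitem{CELM} F. Costanza, M. Eastwood, T. Leistner and B. McMillan, The range
of a connection and a Calabi operator for Lorentzian locally symmetric spaces,
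arXiv preprint, 2023.

\bibitem{DeLeo} R. De Leo, Proof of a Gromov conjecture on the infinitesimal
invertibility of the metric inducing operators, arXiv:1711.01709.

\bibitem{DZ} S. Dyatlov and M. Zworski, Microlocal analysis of forced waves,
\emph{Pure Appl. Anal.} 1 (2019), 359--384.

\bibitem{Fogelsanger} A. Fogelsanger, \emph{The generic rigidity of minimal
cycles}, Ph.D. thesis, Cornell University, 1988.

\bibitem{GGS} R. Garcia, C. Gutierrez and J. Sotomayor, Structural stability of
asymptotic lines on surfaces immersed in $\R^3$, \emph{Bull. Sci. Math.} 123
(1999), 599--622.

\bibitem{Ghomi} M. Ghomi, Open problems in geometry of curves and surfaces,
manuscript, 2019.

\bibitem{Giroux} E. Giroux, Convexit\'e en topologie de contact,
\emph{Comment. Math. Helv.} 66 (1991), 637--677.

\bibitem{Gluck} H. Gluck, Almost all simply connected closed surfaces are rigid,
in \emph{Geometric Topology}, Lecture Notes in Math. 438, Springer, 1975,
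225--239.

\bibitem{Gromov} M. Gromov, \emph{Partial Differential Relations}, Springer,
1986.

\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators III}, Springer, 1985.

\bibitem{Nirenberg} L. Nirenberg, Rigidity of a class of closed surfaces, in
\emph{Nonlinear Problems}, Univ. of Wisconsin Press, 1963, 177--193.

\bibitem{OAI1} OpenAI, A smooth metric with no local isometric immersion into
three-space, preprint, github.com/openai/math, 2026.

\bibitem{OAI2} OpenAI, Smooth isometric immersions of closed surfaces into
Euclidean four-space, preprint, github.com/openai/math, 2026.

\bibitem{PdM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical
Systems}, Springer, 1982.

\bibitem{Peixoto} M.~M. Peixoto, Structural stability on two-dimensional
manifolds, \emph{Topology} 1 (1962), 101--120.

\bibitem{Schwartz} A.~J. Schwartz, A generalization of a Poincar\'e--Bendixson
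theorem to closed two-dimensional manifolds, \emph{Amer. J. Math.} 85 (1963),
453--458.

\bibitem{Yau} S.-T. Yau, Problem section, in \emph{Seminar on Differential
Geometry}, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\end{thebibliography}
\end{document}
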